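\documentclass[a4paper,11pt]{article}
\usepackage[top=2.5cm,bottom=2.5cm,left=2.2cm,right=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{indentfirst,enumerate,microtype,cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\surp}{sp}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
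\newcommand{\bz}{\mathbf z}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\normop}[1]{\lVert #1\rVert_{\mathrm{op}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks[1]

\begin{document}
\title{\bfseries The least positive discrepancy of graphs\\ far from Tur\'an graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-3.5em}

\begin{abstract}
We determine, up to an absolute constant factor, the least positive discrepancy of an $n$-vertex graph at edit distance at least $\eps n^2$ from all Tur\'an graphs. It is $\eps^{5/8}n^{5/4}+\min\{\eps n^2,n\}$, for every $n$ and every $\eps$ between $n^{-2}$ and a small constant. The proof rests on a structural theorem for graphs with small least eigenvalue. This theorem also gives surplus $\Omega_r(m^{5/8})$ in $K_r$-free graphs with $m$ edges, and the bound $\Omega(N^{1/4})$ in Chowla's cosine problem.

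\smallskip
\noindent\textbf{Keywords:} positive discrepancy, Tur\'an graph, least eigenvalue, second eigenvalue, MaxCut
\end{abstract}

\section{Introduction}

We consider finite simple graphs. Let $G$ have $n\ge2$ vertices, $e(G)$ edges and density $p=e(G)/\binom n2$. Its \emph{positive discrepancy} is
\[
\disc^+(G)=\max_{U\subseteq V(G)}\disc_G(U),\qquad\text{where}\qquad \disc_G(U)=e(G[U])-p\binom{|U|}2 .
\]
Its \emph{surplus} $\surp(G)$ is the size of a largest cut minus $e(G)/2$. The eigenvalues of its adjacency matrix $A(G)$ are denoted by $\lambda_1(G)\ge\dots\ge\lambda_n(G)$.

The \emph{edit distance} $\ed(G,H)$ of two $n$-vertex graphs is the least number of pairs whose adjacency must be changed in $G$ to produce a copy of $H$. For $1\le r\le n$, the \emph{Tur\'an graph} $T_r(n)$ is the complete $r$-partite graph on $n$ vertices with parts as equal as possible. We call $G$ \emph{$\eps$-far from every Tur\'an graph} if $\ed(G,T_r(n))\ge\eps n^2$ for $r=1,\dots,n$. We write $\ed_c(G)$ for the least edit distance from $G$ to a vertex-disjoint union of cliques.

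Tur\'an graphs have positive discrepancy $O(n)$. R\"aty, Sudakov and Tomon~\cite{RST} conjectured that graphs far from them have positive discrepancy $\Omega(n^{5/4})$, the order attained by a construction of de Caen~\cite{Ca}. Building on work of Jin, Milojevi\'c, Tomon and Zhang~\cite{JMTZ}, Janzer, Tomon and Yip~\cite{JTY} obtained $n^{5/4-o(1)}$. The conjecture was then proved by Xu and Zhou and, independently, by Yip.

\begin{thm}[\cite{XZ,Yip}]\label{thm:known}
For each $\eps>0$ there is $c_\eps>0$ such that every $n$-vertex graph $G$ that is $\eps$-far from every Tur\'an graph has $\disc^+(G)\ge c_\eps n^{5/4}$. If $G$ is regular, then also $\lambda_2(G)\ge c_\eps n^{1/4}$.
\end{thm}

Neither paper determines how $c_\eps$ depends on $\eps$. For $\eps$ tending to zero, Yip~\cite{Yip} showed that $\surp(G)\le n^\gamma$ with $\gamma<5/4$ forces $\ed_c(G)\le n^{2-\alpha}$ for some $\alpha=\alpha(\gamma)>0$ and large $n$. Our main result gives the correct order of the positive discrepancy in both $\eps$ and $n$.

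\begin{thm}\label{thm:main}
Let $\varphi(n,\eps)=\eps^{5/8}n^{5/4}+\min\{\eps n^2,n\}$. There are absolute constants $c,C,\eps_0>0$ with the following properties.
\begin{enumerate}[(i)]
\item For all $n$ and $\eps>0$, every $n$-vertex graph $G$ that is $\eps$-far from every Tur\'an graph satisfies $\disc^+(G)\ge c\,\varphi(n,\eps)$.
\item For all $n$ and $\eps$ with $n^{-2}\le\eps\le\eps_0$, some such graph satisfies $\disc^+(G)\le C\varphi(n,\eps)$.
\end{enumerate}
\end{thm}

Thus the minimum has order $\eps n^2$ for $\eps\le n^{-1}$, order $n$ for $n^{-1}\le\eps\le n^{-2/5}$, and order $\eps^{5/8}n^{5/4}$ for $\eps\ge n^{-2/5}$. The second eigenvalue depends on $\eps$ in a different way.

\begin{thm}\label{thm:eigenvalue}
There is an absolute constant $c>0$ such that every regular $n$-vertex graph $G$ that is $\eps$-far from every Tur\'an graph satisfies $\lambda_2(G)\ge c\min\{\eps^{1/4}n^{1/4},\eps^{2/3}n^{1/3}\}$.
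\end{thm}

For $\eps\ge n^{-1/5}$ the minimum is $(\eps n)^{1/4}$, and this order is attained (see Section~\ref{sec:sharp}). We do not know the correct order for $n^{-1/2}\ll\eps\ll n^{-1/5}$. The argument has two further consequences.

\begin{cor}\label{cor:surplus}
There is an absolute constant $c>0$ such that $\surp(G)\ge c\ed_c(G)^{5/8}$ for every graph $G$, and $\surp(G)\ge c\,(m/r)^{5/8}$ for every $K_r$-free graph $G$ with $m$ edges.
\end{cor}

\begin{cor}\label{cor:chowla}
There is an absolute constant $c>0$ such that every set $\mathcal S$ of $N$ positive integers satisfies $\min_{x\in\R}\sum_{s\in\mathcal S}\cos(sx)\le-cN^{1/4}$.
\end{cor}

The first bound in Corollary~\ref{cor:surplus} is sharp, and it gives the optimal value $\alpha=2-8\gamma/5$ in Yip's result for $1\le\gamma<5/4$. The second improves Yip's bound $m^{0.614-o(1)}$ for fixed $r$~\cite{Yip}. Corollary~\ref{cor:chowla} removes the logarithm from Shankar's bound $(N/\log 2N)^{1/4}$~\cite{Sh}. The conjectured exponents in these two problems (more than $3/4$, and $1/2$) remain out of reach.

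All the lower bounds that involve a fractional power come from Theorem~\ref{thm:structure}. In its simplest form, it says that if $\lambda_n(G)\ge-\mu$ with $\mu\ge1$, then $A(G)$ is within squared Frobenius distance $O(\mu^4n)$ of a sum of all-ones blocks with small pairwise overlaps. Structure theorems of this kind go back to Hoffman~\cite{Ho} and Kim, Koolen and Yang~\cite{KKY}, who treat fixed $\mu$.

As in~\cite{JMTZ,XZ,Yip}, our starting point is that $A(G)$ equals its entrywise square. We do not use the eigenvalue recursions of those papers. Instead we represent the vertices by vectors and show that the sum of their third tensor powers is nearly orthogonally decomposable. This is a stable form, for these particular tensors, of the theorem of Boralevi, Draisma, Horobe\c t and Robeva~\cite{BDHR} that a symmetric tensor of order three is orthogonally decomposable exactly when its algebra is associative. On the circle group, Shankar~\cite{Sh} obtained a related decomposition by a Markov chain argument, with a logarithmic loss. Our passage from the surplus to a spectral condition is a smooth version of an argument in~\cite{JTY}.

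Section~\ref{sec:prelim} fixes notation and collects some simple facts. Section~\ref{sec:cliques} contains the structural theorem and its consequences for edit distance. The results above are proved in Section~\ref{sec:main}, and the tensor estimate is proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ for an absolute constant $C$. The complement of $G$ is $\overline G$, the degree of $v$ is $d_G(v)$, and the average degree is $d(G)$. A union of cliques is always vertex-disjoint. It is \emph{balanced} if the orders of its components differ by at most one. Let $\ed_{bc}(G)$ be the least edit distance from $G$ to a balanced union of cliques. Then $G$ is $\eps$-far from every Tur\'an graph exactly when $\ed_{bc}(\overline G)\ge\eps n^2$.

The symbols $I$, $J$ and $\one_U$ denote the identity matrix, the all-ones matrix and the indicator vector of $U$. For a vector, matrix or tensor, $\norm{\cdot}$ is the Euclidean (Frobenius) norm of its array of entries and $\ip\cdot\cdot$ is the corresponding inner product. The operator norm is $\normop\cdot$. Applying a linear map $L$ to some factors of a tensor multiplies its norm by at most $\normop L$. We write $X\preceq Y$ if $Y-X$ is positive semidefinite.

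Call real numbers $(\mu_v)_{v\in V(G)}$ \emph{admissible} for $G$ if
\[
\mu_v\ge1\ \text{ for all }v\qquad\text{and}\qquad M=A(G)+\diag(\mu_v)\succeq0 .
\]
They remain admissible for every induced subgraph. Given admissible numbers, we choose vectors $\bx_v$ with $\ip{\bx_u}{\bx_v}=M_{uv}$ and put
\[
F=\sum_v\bx_v^{\otimes2},\qquad \Omega=\sum_v\bx_v^{\otimes3},\qquad T=\sum_v\bx_v^{\otimes4},\qquad \cE=\sum_v\mu_v^4 .
\]
Since $\norm{\sum_v\bx_v^{\otimes k}}^2=\sum_{u,v}M_{uv}^k=2e(G)+\sum_v\mu_v^k$, we have
\begin{equation}\label{eq:norms}
\norm F^2\le\norm\Omega^2\le\norm T^2\le\norm F^2+\cE .
\end{equation}
For two arrays of the same shape, $X\approx Y$ means $\norm{X-Y}^2\lesssim\cE$. This relation survives a bounded number of applications of the triangle inequality and of maps with operator norm $O(1)$.

\begin{lemma}\label{lem:overlap}
Let $(\mu_v)$ be admissible, and let $\bz$ be a vector with $\norm\bz^2\le2.4$. If $\ip{\bx_v}\bz\ge1.8$ for all $v$ in a set $U$, then $\sum_{v\in U}1/\mu_v\le3$.
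\end{lemma}
\begin{proof}
Let $\omega=\sum_{v\in U}1/\mu_v$ and $\by=\sum_{v\in U}\bx_v/\mu_v$. Then $\norm\by^2\le\omega^2+\omega$ and $\ip\by\bz\ge1.8\omega$. So $3.24\omega^2\le2.4(\omega^2+\omega)$, which gives $\omega\le3$.
\end{proof}

For a finite family of nonnegative numbers $k_i$, with the maximum of the empty family taken to be $0$, we have
\begin{equation}\label{eq:excess}
\sum_ik_i-\max_ik_i\le\Bigl(\sum_{i\ne j}k_ik_j\Bigr)^{1/2}.
\end{equation}
Indeed, the square of the left side is at most $(\sum k_i)(\sum k_i-\max k_i)\le(\sum k_i)^2-\sum k_i^2$.

The next lemma lists known facts. Parts (i) and (ii) are Lemma~4.1 and the first step in the proof of Lemma~4.2 of~\cite{XZ}. Part (iii) is \cite[Lemma~2.1]{JTY}, and part (iv) is from~\cite{EGK}.

\begin{lemma}\label{lem:known}
Let $G$ be a graph of order $n\ge2$ and density $p$, and let $D=\disc^+(G)$.
\begin{enumerate}[(i)]
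\item $\sum_v|d_G(v)-d(G)|\le2n\sqrt{2D}$.
\item $\sigma^\top\bigl(A(G)-p(J-I)\bigr)\sigma\le8D$ for every $\sigma\in\{-1,1\}^n$.
\item $\surp(\overline G)\le2D+n/4$.
\item If $G$ has no isolated vertex, then $\surp(G)\ge n/6$.
\end{enumerate}
\end{lemma}

\section{Approximating graphs by unions of cliques}\label{sec:cliques}

We first describe the graphs that have small admissible numbers and bound their distance to a union of cliques. We then treat vertices with larger $\mu_v$, and finally we balance the cliques.

\subsection{A structural theorem via tensor decomposition}

The following proposition is the technical core of the paper. We postpone its proof to Appendix~\ref{app}.

\begin{prop}\label{prop:tensor}
Let $(\mu_v)$ be admissible for $G$. In some Euclidean space containing the vectors $\bx_v$, there are orthonormal vectors $\bg_1,\dots,\bg_r$ and real numbers $q_1,\dots,q_r$ (possibly $r=0$) such that $\Omega\approx\sum_iq_i\bg_i^{\otimes3}$.
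\end{prop}

\begin{thm}\label{thm:structure}
Let $(\mu_v)$ be admissible for $G$. There are sets $C_1,\dots,C_r\subseteq V(G)$ such that
\begin{enumerate}[(i)]
\item $\norm{A(G)-\sum_i\one_{C_i}\one_{C_i}^\top}^2\lesssim\sum_v\mu_v^4$;
\item every vertex $v$ lies in at most $2\mu_v$ of the sets;
\item $\sum_{v\in C_i\cap C_j}1/\mu_v\le3$ whenever $i\ne j$.
\end{enumerate}
\end{thm}
\begin{proof}
Take the vectors $\bg_i$ from Proposition~\ref{prop:tensor}, and put $a_{vi}=\ip{\bx_v}{\bg_i}$. The error there is least when $q_i=\ip\Omega{\bg_i^{\otimes3}}=\sum_va_{vi}^3$, so we take these coefficients. After changing the signs of some $\bg_i$, we have $q_i\ge0$. Then $\norm\Omega^2-\sum_iq_i^2\lesssim\cE$. Let
\[
C_i=\{v:a_{vi}\ge0.9\}.
\]
Part (ii) holds because $\sum_ia_{vi}^2\le\mu_v$. Part (iii) is Lemma~\ref{lem:overlap} with $\bz=\bg_i+\bg_j$.

For (i), put $\delta_i=\sum_va_{vi}^2(1-a_{vi})^2$. Expanding the squares and using~\eqref{eq:norms}, we get
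\begin{equation}\label{eq:three}
\Bigl\|F-\sum_iq_i\bg_i^{\otimes2}\Bigr\|^2+\Bigl\|T-\sum_iq_i\bg_i^{\otimes4}\Bigr\|^2+2\sum_iq_i\delta_i=\norm F^2+\norm T^2-2\sum_iq_i^2\lesssim\cE .
\end{equation}
All terms on the left are nonnegative, so each is $O(\cE)$.

Let $Z=(a_{vi})$, $Z'=(a_{vi}^2)$ and $Q=\diag(q_i)$, and let $B$ be the matrix with columns $\one_{C_i}$. The $(i,j)$ entries of $Z^\top Z$, $Z'^\top Z$ and $Z'^\top Z'$ are
\[
\ip F{\bg_i\otimes\bg_j},\qquad\ip\Omega{\bg_i\otimes\bg_i\otimes\bg_j},\qquad\ip T{\bg_i\otimes\bg_i\otimes\bg_j\otimes\bg_j}.
\]
Hence each of these three matrices is $\approx Q$, and so $(Z'-Z)^\top(Z'-Z)\approx0$. The diagonal entries of this matrix are the $\delta_i$, so $\sum_i\delta_i^2\lesssim\cE$.

The $(v,i)$ entry of $B-Z'$ is both $O(a_{vi}^2)$ and $O(|a_{vi}(1-a_{vi})|)$. Thus the off-diagonal entries of $(B-Z')^\top(B-Z')$ are at most a constant times those of $Z'^\top Z'$ in absolute value, and its diagonal entries are $O(\delta_i)$. So this matrix is also $\approx0$. For $\Theta=B-Z$ we have
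\[
0\preceq\Theta^\top\Theta\preceq2(B-Z')^\top(B-Z')+2(Z'-Z)^\top(Z'-Z).
\]
Therefore $\Theta^\top\Theta\approx0$, and its diagonal entries are $O(\delta_i)$. By~\eqref{eq:three},
\[
\norm{Z\Theta^\top}^2=\ip{Z^\top Z}{\Theta^\top\Theta}=\ip Q{\Theta^\top\Theta}+O(\cE)\lesssim\cE .
\]
Since also $\norm{\Theta\Theta^\top}=\norm{\Theta^\top\Theta}$, we obtain $BB^\top\approx ZZ^\top$.

Let $P$ be the projection onto the orthogonal complement of the $\bg_i$. Then $M-ZZ^\top$ is the Gram matrix of the vectors $P\bx_v$, so its norm is $\norm{PFP}$. By~\eqref{eq:three}, $PFP\approx0$. Finally $A(G)\approx M$, and so $A(G)\approx BB^\top$.
\end{proof}

\begin{cor}\label{cor:edit}
If $(\mu_v)$ is admissible for $G$, then $\ed_c(G)\lesssim\sum_v\mu_v^4+\bigl(\sum_v\mu_v\bigr)^{3/2}$.
\end{cor}
\begin{proof}
Take the sets from Theorem~\ref{thm:structure}, and put $k_i=|C_i|$ and $I(v)=\{i:v\in C_i\}$. Assign each vertex to a largest set containing it. Let $H$ be the union of cliques in which two vertices are adjacent when they are assigned to the same set.

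By (i), the number of sets containing both $u$ and $v$ equals $A(G)_{uv}$ for all but $O(\cE)$ pairs. If $G$ and $H$ differ on one of the remaining pairs, then both its vertices lie in a set $C_i$ to which one of them is not assigned. By~\eqref{eq:excess}, the Cauchy--Schwarz inequality and (iii), the number of such pairs is at most
\[
\sum_v\Bigl(\sum_{\substack{i,j\in I(v)\\ i\ne j}}k_ik_j\Bigr)^{1/2}\le\Bigl(\sum_v\mu_v\Bigr)^{1/2}\Bigl(\sum_{i\ne j}k_ik_j\sum_{v\in C_i\cap C_j}\frac1{\mu_v}\Bigr)^{1/2}\le\Bigl(3\sum_v\mu_v\Bigr)^{1/2}\sum_ik_i .
\]
By (ii), $\sum_ik_i\le2\sum_v\mu_v$.
\end{proof}

The next lemma adds a small set of vertices at a cost involving only the squares of the $\mu_v$.

\begin{lemma}\label{lem:extend}
Let $(\mu_v)$ be admissible for an $n$-vertex graph $G$, and let $V(G)=V_1\cup V_2$ be a partition. Put $\tau=\ed_c(G[V_1])+|V_2|^2+\sum_{v\in V(G)}\mu_v^2$. Then $\ed_c(G)\lesssim\tau+n\bigl(\sum_{u\in V_2}\mu_u\bigr)^{1/2}$.
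\end{lemma}
\begin{proof}
Let $C_1,C_2,\dots$ be the components of a union of cliques on $V_1$ closest to $G[V_1]$. Put $k_i=|C_i|$, and let $\bc_i$ be the average of $\bx_v$ over $C_i$. The matrix $\Gamma=M[V_1]-\sum_i\one_{C_i}\one_{C_i}^\top$ satisfies $\norm\Gamma^2\lesssim\tau$. Call an ordered pair $(i,j)$ \emph{bad} if the average entry of $\Gamma$ on $C_i\times C_j$ exceeds $0.1$. Then
\begin{equation}\label{eq:bad}
\sum_{(i,j)\text{ bad}}k_ik_j\lesssim\tau .
\end{equation}
Discard every $C_i$ for which $(i,i)$ is bad, and treat its vertices as isolated. By~\eqref{eq:bad} this costs $O(\tau)$ changes, and $\norm\Gamma^2\lesssim\tau$ still holds when the discarded terms are omitted from $\Gamma$. If $i\ne j$ are kept and $(i,j)$ is not bad, then $\norm{\bc_i+\bc_j}^2\le2.4$.

Let $P$ be the projection of $\R^{V_1}$ onto the orthogonal complement of the kept vectors $\one_{C_i}$. Let $X$ be the matrix with rows $\bx_v^\top$, $v\in V_1$. For $u\in V_2$, the vector $\bb_u=X\bx_u$ is the indicator of the neighborhood of $u$ in $V_1$. The matrix $F_2=\sum_{u\in V_2}\bx_u\bx_u^\top$ satisfies $\norm{F_2}^2=\norm{M[V_2]}^2\le\tau$. Also $\norm{X^\top PX}=\norm{PM[V_1]P}=\norm{P\Gamma P}$. Hence
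\[
\sum_{u\in V_2}\norm{P\bb_u}^2=\ip{F_2}{X^\top PX}\lesssim\tau .
\]

Let $I(u)$ be the set of kept indices $i$ with $\ip{\bx_u}{\bc_i}\ge0.9$. If $u$ is adjacent to a fraction $a=\ip{\bx_u}{\bc_i}$ of a kept set $C_i$, then $C_i$ contributes $k_ia(1-a)$ to $\norm{P\bb_u}^2$. Every neighbor of $u$ in $V_1$ outside the kept sets contributes $1$. So $\bb_u$ differs from $\sum_{i\in I(u)}\one_{C_i}$ in at most $10\norm{P\bb_u}^2$ coordinates.

Put $u$ into a largest $C_i$ with $i\in I(u)$, or isolate it if $I(u)=\emptyset$. The pairs inside $V_2$ cost at most $|V_2|^2$ changes. By~\eqref{eq:excess}, the total number of changes is at most
\[
O(\tau)+\sum_{u\in V_2}\Bigl(\sum_{\substack{i,j\in I(u)\\ i\ne j}}k_ik_j\Bigr)^{1/2}.
\]
Split each inner sum into bad pairs and other pairs. By~\eqref{eq:bad}, the bad pairs contribute $O(|V_2|\sqrt\tau)=O(\tau)$. For any other pair, Lemma~\ref{lem:overlap} with $\bz=\bc_i+\bc_j$ gives $\sum_{u:\,i,j\in I(u)}1/\mu_u\le3$. As in the proof of Corollary~\ref{cor:edit}, these pairs contribute at most $(3\sum_{u\in V_2}\mu_u)^{1/2}\sum_ik_i$, and here $\sum_ik_i\le n$.
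\end{proof}

\subsection{Balancing the cliques}

The following lemma sharpens~\cite[Lemma~3.6]{XZ} by the same argument, counting $O(d(G)+1)$ changes rather than $n$ for each vertex that is moved.

\begin{lemma}\label{lem:balance}
Every $n$-vertex graph $G$ satisfies $\ed_{bc}(G)\lesssim\ed_c(G)+\sum_v|d_G(v)-d(G)|+n$.
\end{lemma}
\begin{proof}
Let $H$ be a union of cliques closest to $G$, with components of orders $a_i$, and let $k=d(G)+1$. Then
\[
W:=\sum_ia_i|a_i-k|=\sum_v|d_H(v)-d(G)|\le2\ed_c(G)+\sum_v|d_G(v)-d(G)|.
\]
It suffices to show that $\ed_{bc}(H)\lesssim W+n$. If $W\ge nk/10$, then $e(H)\le\sum_ia_i^2\le W+nk\lesssim W$, and we delete all edges.

Suppose that $W<nk/10$. If $a_i\notin[k/2,2k]$, then $|a_i-k|\ge\max\{a_i,k\}/2$. So these components contain at most $2W$ edges, which we delete, and $s\le2W/k<n/5$ vertices. Let $a_1,\dots,a_r$ be the other orders. Then $2n/(5k)\le r\le2n/k$ and $\sum_{i\le r}|a_i-k|\le2W/k$. It follows that $|rk-n|\le4W/k$ and $\sum_{i\le r}|a_i-n/r|\le6W/k$. Thus moving $O(W/k+r)$ vertices produces $r$ cliques of orders $\lfloor n/r\rfloor$ or $\lceil n/r\rceil$. Each move costs $O(k)$ changes, for a total of $O(W+n)$.
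\end{proof}

\section{From small discrepancy to the optimal edit distance}\label{sec:main}

\subsection{Three results on surplus and positive discrepancy}

Janzer, Tomon and Yip~\cite{JTY} showed that a graph of small surplus has a large induced subgraph with small least eigenvalue. We need admissible numbers that vary with the vertex, and we obtain them by replacing the quadratic penalty in their argument with a barrier function.

\begin{lemma}\label{lem:barrier}
For every graph $G$ and every $\Lambda>0$, there are numbers $z_v\ge0$ and admissible numbers $\mu_v$ such that $\sum_vz_v\le2\surp(G)/\Lambda$ and $\mu_v\lesssim1+\Lambda(z_v^{2/3}+z_v^{3/2})$ for all $v$.
\end{lemma}
\begin{proof}
Let $A=A(G)$. The function $-\by^\top A\by$ is affine in each coordinate, so its maximum on $[-1,1]^n$ is attained at a sign vector and equals $4\surp(G)$. Let $\psi(y)=y^6(1-y^2)^{-4}$ on $(-1,1)$. Then $0\le\psi''(y)\lesssim y^4(1-y^2)^{-6}$. Considering $y^2\le1/2$ and $y^2>1/2$ separately gives $\psi''\lesssim\psi^{2/3}+\psi^{3/2}$.

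The function $-\by^\top A\by-2\Lambda\sum_v\psi(y_v)$ tends to $-\infty$ at the boundary of $(-1,1)^n$, so it has a maximum at an interior point $\by$. The maximum is nonnegative, so the numbers $z_v=\psi(y_v)$ satisfy $2\Lambda\sum_vz_v\le4\surp(G)$. The Hessian at $\by$ is negative semidefinite, that is, $A+\Lambda\diag(\psi''(y_v))\succeq0$. Take $\mu_v=1+\Lambda\psi''(y_v)$.
\end{proof}

\begin{thm}\label{thm:surplus}
Every $n$-vertex graph $G$ satisfies $\ed_c(G)\lesssim(\surp(G)+n)^{8/5}$.
\end{thm}
\begin{proof}
Let $\beta=\surp(G)+n$, and apply Lemma~\ref{lem:barrier} with $\Lambda=\beta^{1/5}$, so that $\sum_vz_v\lesssim\beta^{4/5}$. Let
\[
V_1=\{v:z_v\le1\},\qquad V_2=\{v:1<z_v\le\beta^{1/5}\},\qquad V_3=\{v:z_v>\beta^{1/5}\}.
\]
Since $|V_3|\lesssim\beta^{3/5}$, isolating the vertices of $V_3$ costs $O(\beta^{8/5})$ changes.

On $V_1$ we have $\mu_v\lesssim1+\Lambda z_v^{2/3}$. Using H\"older's inequality for the second estimate, we get
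\[
\sum_{v\in V_1}\mu_v^4\lesssim n+\Lambda^4\sum_vz_v\lesssim\beta^{8/5},\qquad
\sum_{v\in V_1}\mu_v\lesssim n+\Lambda\Bigl(\sum_vz_v\Bigr)^{2/3}n^{1/3}\lesssim\beta^{16/15}.
\]
By Corollary~\ref{cor:edit}, $\ed_c(G[V_1])\lesssim\beta^{8/5}$.

On $V_2$ we have $\mu_v\lesssim\Lambda z_v^{3/2}$. Hence
\[
|V_2|^2\lesssim\beta^{8/5},\qquad\sum_{v\in V_2}\mu_v^2\lesssim\Lambda^2\beta^{2/5}\sum_vz_v\lesssim\beta^{8/5},\qquad\sum_{v\in V_2}\mu_v\lesssim\Lambda\beta^{1/10}\sum_vz_v\lesssim\beta^{11/10}.
\]
Lemma~\ref{lem:extend} now gives $\ed_c(G[V_1\cup V_2])\lesssim\beta^{8/5}+\beta^{31/20}\lesssim\beta^{8/5}$.
\end{proof}

The last lemma covers small $\eps$. When $G$ and $\overline G$ both have at least $n$ edges, it follows from a theorem of Bollob\'as and Scott~\cite{BS}. We include a direct proof for all graphs.

\begin{lemma}\label{lem:small}
Every graph $G$ of order $n\ge2$ satisfies $\min\{e(G),e(\overline G),n\}\lesssim\disc^+(G)$.
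\end{lemma}
\begin{proof}
Let $G'$ be whichever of $G$ and $\overline G$ has fewer edges. We may assume that $m=e(G')>0$. On the edges of $G'$, the entries of $N=A(G)-p(J-I)$ have absolute value at least $1/2$. Take a maximal matching of $G'$, with $\nu$ edges. Choose a sign vector $\sigma$ uniformly at random subject to $\sigma_u\sigma_vN_{uv}>0$ for each edge $uv$ of the matching. The expectation of $\sigma^\top N\sigma$ is at least $\nu$, so $\nu\le8\disc^+(G)$ by Lemma~\ref{lem:known}(ii). This suffices if $\nu\ge n/20$.

Otherwise $n>20$, and the unmatched vertices form an independent set $U$ of $G'$ with $|U|\ge0.9n$. If $G'=\overline G$, then $\disc_G(U)=m\binom{|U|}2/\binom n2\ge m/2$. If $G'=G$, let $U'$ contain all vertices outside $U$, and each vertex of $U$ independently with probability $1/2$. Every edge lies in $U'$ with probability at least $1/2$. By Maclaurin's inequality, the expectation of $\binom{|U'|}2$ is at most $0.55^2\binom n2$. So the expectation of $\disc_G(U')$ is at least $m/6$.
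\end{proof}

\subsection{Proofs of the lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $D=\disc^+(G)$ and $t=\ed_{bc}(\overline G)\ge\eps n^2$. By Theorem~\ref{thm:surplus} and Lemma~\ref{lem:known}(iii), $\ed_c(\overline G)\lesssim(D+n)^{8/5}$. The degree deviations of $G$ and $\overline G$ agree in absolute value, so Lemmas~\ref{lem:balance} and~\ref{lem:known}(i) give
\[
t\lesssim(D+n)^{8/5}+n\sqrt D+n\lesssim(D+n)^{8/5}.
\]
The empty graph and the complete graph are Tur\'an graphs, so $t\le\min\{e(G),e(\overline G)\}$. By Lemma~\ref{lem:small}, $\min\{t,n\}\lesssim D$. If $t\ge n$, then $n\lesssim D$, and hence $t^{5/8}\lesssim D$. If $t<n$, then $t^{5/8}\le t\lesssim D$ because $t$ is a positive integer. In both cases $\varphi(n,\eps)\le t^{5/8}+\min\{t,n\}\lesssim D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigenvalue}]
A regular union of cliques is balanced, so $\overline G$ is not a union of cliques. It therefore contains an induced path on three vertices, and $\lambda_n(\overline G)\le-\sqrt2$ by interlacing. As $G$ is regular, $\mu:=-\lambda_n(\overline G)=1+\lambda_2(G)$. Since $\mu\ge\sqrt2$, we get $\mu\lesssim\lambda_2(G)$. The constant numbers $\mu_v=\mu$ are admissible for $\overline G$. By Lemma~\ref{lem:balance} and Corollary~\ref{cor:edit},
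\[
\eps n^2\le\ed_{bc}(\overline G)\lesssim\mu^4n+\mu^{3/2}n^{3/2}.
\]
Hence $(\eps n)^{1/4}\lesssim\mu$ or $\eps^{2/3}n^{1/3}\lesssim\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surplus}]
We may assume that $G$ has an edge and no isolated vertex. Then $n\lesssim\surp(G)$ by Lemma~\ref{lem:known}(iv), so Theorem~\ref{thm:surplus} gives $\ed_c(G)+n\lesssim\surp(G)^{8/5}$.

Now let $G$ be $K_r$-free, and let $a_i$ be the component orders of a closest union of cliques. By Tur\'an's theorem, $G$ misses at least $a_i^2/(2r)-a_i/2$ edges of the $i$th clique. Thus $\sum_ia_i^2\le r(2\ed_c(G)+n)$, and $m\le\ed_c(G)+\sum_ia_i^2\lesssim r\surp(G)^{8/5}$.
\end{proof}

For Corollary~\ref{cor:chowla} we follow the plan of~\cite{JMTZ}: find a clique in a Cayley graph and compare it with its translates. An approximate clique is enough.

\begin{proof}[Proof of Corollary~\ref{cor:chowla}]
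Let $\mu=-2\min_x\sum_{s\in\mathcal S}\cos(sx)$ and $d=2N$. Take a prime $n>2\max\mathcal S$ with $n>2(d+\mu)$. Let $G$ be the Cayley graph of $\Z_n$ with connection set $\mathcal S\cup-\mathcal S$. It is $d$-regular, and its eigenvalues $2\sum_s\cos(2\pi js/n)$ are at least $-\mu$. So $\mu\ge1$, and the numbers $\mu_v=\mu$ are admissible. Suppose that $\mu^4\le\eta d$ for a small absolute constant $\eta$. Below, $o(1)$ denotes a quantity that tends to $0$ with $\eta$, uniformly in everything else.

Take the sets from Theorem~\ref{thm:structure}. By (i), $\sum_i|C_i|^2\ge dn/2$, and the sets contain $O(\eta dn)$ nonadjacent ordered pairs, counted with multiplicity and including equal vertices. By (ii), the sets with $|C_i|<d/(8\mu)$ contribute at most $dn/4$ to $\sum_i|C_i|^2$. So some $C_i$ has $|C_i|\ge d/(8\mu)$ and $O(\eta|C_i|^2)$ nonadjacent pairs. Delete its vertices with more than $\sqrt\eta\,|C_i|$ non-neighbors in $C_i$. This leaves a set $C$ of size $k\ge d/(16\mu)$ in which every vertex has $(1-o(1))k$ neighbors. Note that $\mu^2/k=o(1)$.

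For $t\in\Z_n$, let $\bc_t$ and $F_t$ be the averages of $\bx_v$ and $\bx_v\bx_v^\top$ over $v\in C+t$. Put $\rho(t)=\ip{\bc_0}{\bc_t}$, so that $\ip{\bc_s}{\bc_t}=\rho(t-s)$. We have $\norm{\bc_t}^2=1+o(1)$ and $\norm{F_t}^2=1+o(1)$. Since $\bc_t^\top F_t\bc_t\ge\norm{\bc_t}^4$,
\[
\norm{F_t-\bc_t\bc_t^\top}^2\le\norm{F_t}^2-\norm{\bc_t}^4=o(1).
\]
The off-diagonal entries of $M$ are $0$ or $1$, so $\rho(t)=\ip{F_0}{F_t}+o(1)=\rho(t)^2+o(1)$. Thus $\norm{\bc_0-\bc_t}^2$ is $o(1)$ or $2+o(1)$ for each $t$. By the triangle inequality, $\Gamma=\{t:\rho(t)>1/2\}$ is a subgroup of $\Z_n$.

At least $k^2/2$ ordered pairs in $C$ are adjacent. So there is $t\ne0$ with $|C\cap(C+t)|\ge k^2/(2d)\ge\mu^2/(512\eta)$. The average $\by$ of $\bx_v$ over this intersection satisfies $\norm\by^2\le1+o(1)$, and its inner products with $\bc_0$ and $\bc_t$ are at least $1-o(1)$. Hence $\norm{\bc_0-\bc_t}=o(1)$ and $t\in\Gamma$. As $n$ is prime, $\Gamma=\Z_n$. But the average of $\rho$ is $(d+\mu)/n<1/2$, a contradiction. Therefore $\mu^4>\eta d$.
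\end{proof}

\subsection{Sharpness}\label{sec:sharp}

We use a version of de Caen's construction~\cite{Ca} with an adjustable number of vertices. If $f$ is a power of $4$, then $\R^f$ has $f/2+1$ orthonormal bases such that vectors from different bases have inner product $\pm f^{-1/2}$; see~\cite{CCKS}.

\begin{lemma}\label{lem:decaen}
Let $f$ be a sufficiently large power of $4$, and let $w$ be an integer with $f/16\le w\le f/2$. There is a graph $H=H(f,w)$ on $wf$ vertices with $f^4\lesssim\ed_c(H)$ such that $A(H)+(1+\sqrt f/2)I$ is positive semidefinite and has all row sums equal to $k(w)=(wf+w\sqrt f+f)/2$.
\end{lemma}
\begin{proof}
Take $w$ of the bases, and a vector $\be$ from one further basis. Change signs so that all $wf$ vectors have inner product $f^{-1/2}$ with $\be$. Then each of the $w$ bases sums to $\sqrt f\,\be$. So the Gram matrix $\Gamma$ of the vectors has row sums $w$, and $\normop\Gamma=w$. Join two vectors if they lie in the same basis or have positive inner product. Let $B$ be the $0$-$1$ matrix of the relation of lying in the same basis. Then
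\[
A(H)+\bigl(1+\tfrac12\sqrt f\bigr)I=\tfrac12\bigl(J+B+\sqrt f\,\Gamma\bigr),
\]
which is positive semidefinite with row sums $k(w)$. It also follows that $\normop{A(H)+I-J/2}\lesssim f^{3/2}$.

Let $K$ be the adjacency matrix of a union of cliques on $V(H)$, plus $I$. Then $K\succeq0$ and $\tr K=wf$, so
\[
\norm{A(H)+I-K}^2=\ip{A(H)+I}J-2\ip{A(H)+I-J/2}K\ge\tfrac12(wf)^2-O(wf^{5/2}).
\]
The left side is twice the number of pairs on which the two graphs differ.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $t=\eps n^2\ge1$. If $t\le n$, take any graph with $\lceil t\rceil$ edges. Its positive discrepancy is at most $\lceil t\rceil$. Every nonempty Tur\'an graph has at least $\lfloor n^2/4\rfloor$ edges, so for small $\eps_0$ this graph is $\eps$-far from every Tur\'an graph.

Suppose that $t>n$. Let $f$ be the least power of $4$ with $f\ge C_1t^{1/4}$. Here $C_1$ is a constant so large that Lemma~\ref{lem:decaen} applies and gives $\ed_c(H(f,w))\ge t$. For small $\eps_0$ we have $f^2\le n$. Let $r=\lceil4n/f^2\rceil$ and $a(w)=(n-wf)/r$. For $f/16\le w\le f/2$ we have $f^2/10\le a(w)\le f^2/4$, while $k(f/16)<f^2/10$ and $k(f/2)>f^2/4$. The difference $k(w)-a(w)$ changes by at most $2f$ when $w$ increases by one. So we can fix $w$ with $|k(w)-a|\le2f$, where $a=a(w)$.

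Let $\overline G$ be the disjoint union of $H(f,w)$ and $r$ cliques of orders $\lfloor a\rfloor$ or $\lceil a\rceil$, with $n$ vertices in all. Then $\ed_{bc}(\overline G)\ge\ed_c(H(f,w))\ge t$.

It remains to bound $\disc^+(G)$. Let $M=A(\overline G)+\diag(\mu_v)$, with $\mu_v=1+\sqrt f/2$ on $H(f,w)$ and $\mu_v=1$ elsewhere. Then $\tr M\lesssim f^{5/2}+n$. The matrix $M$ has $r+1$ positive semidefinite diagonal blocks $M_j$. The block $M_j$ has order $n_j$ and constant row sums $k_j$, so $M_j\succeq(k_j/n_j)J$. Put $N=\sum_jn_j/k_j$. By the Cauchy--Schwarz inequality, $\one_U^\top M\one_U\ge|U|^2/N$ for every $U$. Since $n_j/k_j\le2$ for all $j$,
\[
\ip MJ-\frac{n^2}N\le\sum_jn_jk_j-2an+a^2N=\sum_j\frac{n_j}{k_j}(k_j-a)^2\lesssim f^2+r .
\]
Therefore
\[
2\disc_G(U)=2e(\overline G)\frac{\binom{|U|}2}{\binom n2}-2e(\overline G[U])\le\frac{|U|^2}{n^2}\ip MJ-\one_U^\top M\one_U+\tr M\le O(f^{5/2}+n).
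\]
As $f^{5/2}\lesssim t^{5/8}$, we obtain $\disc^+(G)\lesssim\varphi(n,\eps)$.
\end{proof}

The graph $H=H(f,f/2)$ has $\surp(H)\lesssim f^{5/2}\lesssim\ed_c(H)^{5/8}$, so the first bound in Corollary~\ref{cor:surplus} is sharp. If $f^2/2$ divides $n$ and $\overline G$ consists of $2n/f^2$ copies of $H$, then $G$ is regular and $\lambda_2(G)\le\sqrt f/2$. It is $\eps$-far from every Tur\'an graph for some $\eps$ of order $f^2/n$, so $\lambda_2(G)\lesssim(\eps n)^{1/4}$. Hence Theorem~\ref{thm:eigenvalue} is sharp for $\eps\ge n^{-1/5}$.

We leave open whether $\eps^{2/3}n^{1/3}$ in Theorem~\ref{thm:eigenvalue} can be replaced by $\eps n^{1/2}$, the order given by complements of Latin square graphs. For degree $d$, this asks for $d^2/n\lesssim\mu^2$ in place of $d^2/n\lesssim\mu^3$ in the sparse case. A cubic bound of the same kind appears in~\cite{KGYY} for sesqui-regular graphs.

\appendix
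\section{Appendix: Proof of Proposition~\ref{prop:tensor}}\label{app}

Let $\cV$ be the span of the vectors $\bx_v$. We regard $F$ as a positive definite operator on $\cV$, $\Omega$ as a map $\cV\to\cV\otimes\cV$, and $T$ as an operator on $\cV\otimes\cV$. Both $\Omega$ and $T$ are symmetric in all their indices. With $\alpha_v=\bx_v\otimes\bx_v$, we have
\[
F=\sum_v\bx_v\bx_v^\top,\qquad\Omega=\sum_v\alpha_v\bx_v^\top,\qquad T=\sum_v\alpha_v\alpha_v^\top .
\]
Since $\ip{\alpha_u}{\alpha_v}=M_{uv}^2$,
\begin{equation}\label{eq:R}
\Omega^\top\Omega=F^2+\sum_v(\mu_v^2-\mu_v)\bx_v\bx_v^\top,\qquad T\Omega-\Omega F=\sum_v(\mu_v^2-\mu_v)\alpha_v\bx_v^\top .
\end{equation}
Let $R=(\Omega^\top\Omega)^{1/2}$ and $U=\Omega R^{-1}$. Then $U$ is an isometry from $\cV$ into $\cV\otimes\cV$, and $\Omega=UR$. All coordinates below refer to an orthonormal basis $(\be_i)$ of $\cV$ with $R\be_i=s_i\be_i$.

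We show first that $\Omega$ is concentrated on triples of comparable $s_i$. This lets us normalize $\Omega$ to a bounded product on $\cV$. Under this product, the products of two vertex vectors turn out to be nearly idempotent, and clustering them gives the vectors $\bg_i$.

\begin{lemma}\label{lem:basic}
We have $F\preceq R$, $\tr(R^2-RF)\le\cE$, $F\approx R$, and $\norm{T-URU^\top}^2\le\cE$.
\end{lemma}
\begin{proof}
By~\eqref{eq:R}, $F^2\preceq R^2$, and the square root is operator monotone, so $F\preceq R$. Hence $\tr RF\ge\tr F^2$. Both $\tr(R^2-RF)$ and $\norm{R-F}^2$ are then at most $\tr R^2-\tr F^2=\norm\Omega^2-\norm F^2\le\cE$.

Let $X$ be the matrix with rows $\bx_v^\top$, and let $M_2=(M_{uv}^2)$. Then $X^\top X=F$, $X^\top M_2X=R^2$ and $\Omega^\top T\Omega=X^\top M_2^2X$. Since $XF^{-1}X^\top\preceq I$ and $F^{-1}\succeq R^{-1}$, we get $\Omega^\top T\Omega\succeq R^2F^{-1}R^2\succeq R^3$. Thus
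\[
\ip T{URU^\top}=\tr(R^{-1}\Omega^\top T\Omega)\ge\tr R^2=\norm{URU^\top}^2 .
\]
It follows that $\norm{T-URU^\top}^2\le\norm T^2-\norm\Omega^2\le\cE$.
\end{proof}

The contraction $L$ in the next proof is of a type used for Frobenius algebras by Longo and Roberts~\cite{LR}, and for strong subadditivity of quantum entropy by Lin, Kim and Hsieh~\cite{LKH}. We need no result from these papers.

\begin{lemma}\label{lem:scales}
$\displaystyle\sum_{i,j,k}\Omega_{ijk}^2\Bigl(\frac{s_i-s_j}{s_i+s_j}\Bigr)^2\lesssim\cE$.
\end{lemma}
\begin{proof}
Here we regard $\Omega$ as an element of $\cV^{\otimes3}$. Let $U_1=U\otimes I\otimes I$ and $U_2=I\otimes U\otimes I$. These are isometries from $\cV^{\otimes3}$ into $\cV^{\otimes4}$. The tensors $U_1\Omega$ and $U_2\Omega$ both arise from $URU^\top$ by permuting indices. Since $T$ is symmetric, Lemma~\ref{lem:basic} gives
\begin{equation}\label{eq:assoc}
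\norm{(U_1-U_2)\Omega}\le2\sqrt\cE .
\end{equation}
Let $L=U_2^\top U_1$. Then $\normop L\le1$ and $\ip\xi{(I-L)\xi}=\frac12\norm{(U_1-U_2)\xi}^2$ for every $\xi$. Also $I-L=U_2^\top(U_2-U_1)$, so $\norm{(I-L)\Omega}\le2\sqrt\cE$.

Let $\Omega_i$ be the symmetric matrix $(\Omega_{iab})_{a,b}$. We have $U\by=\sum_i\Omega_iR^{-1}\by\otimes\be_i$ and $U^\top(\be_i\otimes\by)=R^{-1}\Omega_i\by$. Hence
\[
L=\sum_i\Omega_iR^{-1}\otimes R^{-1}\Omega_i\otimes I .
\]
Put $\Delta=R\otimes R^{-1}\otimes I$. Then $L\Delta=\sum_i\Omega_i\otimes R^{-1}\Omega_iR^{-1}\otimes I$ is symmetric. So $\Delta^{-1/2}L\Delta^{1/2}$ is symmetric. It is similar to $L$, so its eigenvalues are at most $1$. This gives
\begin{equation}\label{eq:positive}
(I-L)\Delta\succeq0 .
\end{equation}

Let $\xi=(I+\Delta)^{-1}\Omega$. Then $\xi=\frac12\Omega+\zeta$, where
\[
\zeta_{ijk}=\frac{s_j-s_i}{2(s_i+s_j)}\,\Omega_{ijk}.
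\]
We must show that $\norm\zeta^2\lesssim\cE$. By~\eqref{eq:positive} and~\eqref{eq:assoc},
\begin{equation}\label{eq:upper}
\tfrac12\norm{(U_1-U_2)\xi}^2\le\ip\xi{(I-L)(I+\Delta)\xi}=\ip{\tfrac12\Omega+\zeta}{(I-L)\Omega}\le\cE+2\sqrt\cE\,\norm\zeta .
\end{equation}

For a lower bound, let $\pi_{ab}$ exchange factors $a$ and $b$ of $\cV^{\otimes4}$, and put $\theta=U_1\zeta$. The range of $U$ consists of symmetric tensors, so $\pi_{12}\theta=\theta$. Since $\zeta$ is antisymmetric in its first two indices, $\pi_{13}\theta=-U_2\zeta$. The three vectors $\theta$, $\pi_{13}\theta$, $\pi_{23}\theta$ have equal pairwise inner products, because $\pi_{12}\theta=\theta$. Their sum has nonnegative squared norm, so $\ip\theta{\pi_{13}\theta}\ge-\frac12\norm\theta^2$. Therefore
\[
\norm{(U_1-U_2)\zeta}=\norm{\theta+\pi_{13}\theta}\ge\norm\theta=\norm\zeta .
\]
By~\eqref{eq:assoc}, $\norm{(U_1-U_2)\xi}\ge\norm\zeta-\sqrt\cE$. Together with~\eqref{eq:upper}, this gives $\norm\zeta\le7\sqrt\cE$.
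\end{proof}

Let $\ell_i=\lfloor\log_2s_i\rfloor$. Define a symmetric tensor $S$ by
\[
S_{ijk}=\begin{cases}(s_is_js_k)^{-1/3}\,\Omega_{ijk}&\text{if }\ell_i,\ell_j,\ell_k\text{ differ pairwise by at most }1,\\0&\text{otherwise.}\end{cases}
\]
Like $\Omega$, it is regarded as a map $\cV\to\cV\otimes\cV$. Let $S_i=(S_{iab})_{a,b}$, and define two symmetric operators on $\cV\otimes\cV$ by
\[
H=SS^\top,\qquad K=\sum_iS_i\otimes S_i=(I\otimes S^\top)(S\otimes I).
\]
Their entries are related by $H_{(a,b),(c,d)}=K_{(a,c),(b,d)}=\sum_iS_{iab}S_{icd}=:H_{abcd}$.

\begin{lemma}\label{lem:S}
The following hold.
\begin{enumerate}[(i)]
\item $\normop S\lesssim1$, and hence $\normop K\lesssim1$.
\item Each of $SR$, $SF$, $(R\otimes I)S$ and $(R^{1/2}\otimes R^{1/2})S$ is $\approx\Omega$.
\item Each of $S\Omega^\top$, $SRS^\top$ and $SFS^\top$ is $\approx T$. So is the tensor obtained by multiplying $H_{abcd}$ by any one of $s_a,s_b,s_c,s_d$.
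\item $TS\approx\Omega$ and $KT\approx T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $P_\ell$ project onto the span of the $\be_i$ with $\ell_i=\ell$. Then $S$ is the sum, over the seven pairs $a,b\in\{-1,0,1\}$ with $|a-b|\le1$, of the maps
\[
\sum_\ell\bigl(P_{\ell+a}R^{-1/3}\otimes P_{\ell+b}R^{-1/3}\bigr)\,U\,R^{2/3}P_\ell .
\]
Each of these is an orthogonal direct sum of maps of norm at most $4^{2/3}$.

(ii) Fix $i,j,k$. Let $s^+$ and $s^-$ be the largest and smallest of $s_i,s_j,s_k$, and let $\omega\in[s^-,s^+]$. In the first case of the definition of $S$ we have $s^+<4s^-$, and in the second case $s^+>2s^-$. In both cases,
\[
|\Omega_{ijk}-\omega S_{ijk}|\lesssim\frac{s^+-s^-}{s^++s^-}\,|\Omega_{ijk}| .
\]
Lemma~\ref{lem:scales} and the symmetry of $\Omega$ now give the three claims involving $R$. The claim for $SF$ follows from $F\approx R$.

(iii) By Lemma~\ref{lem:basic}, (i) and (ii),
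\[
T\approx\Omega U^\top\approx SRU^\top=S\Omega^\top\approx SRS^\top\approx SFS^\top .
\]
Transposing gives $T\approx\Omega S^\top\approx(R\otimes I)H$. This is the claim for $s_a$, and the other three follow from the symmetries of $H$ and $T$.

(iv) We have $S^\top S-I=S^\top(S-U)+(S-U)^\top U$. The $(i,j)$ entry of the left side vanishes unless $|\ell_i-\ell_j|\le2$, and then $s_j\le8s_i$. Since $(S-U)R\approx0$,
\[
\norm{(S^\top S-I)R}\le\norm{S^\top(S-U)R}+8\norm{R(S-U)^\top U}\lesssim\sqrt\cE .
\]
Hence $TS\approx SRS^\top S\approx SR\approx\Omega$.

Applying $S$ to the first factor of the tensor $\Omega$ gives $S\Omega^\top\approx T$. Applying $S^\top$ to the two middle factors of $T$ gives $TS\approx\Omega$, up to the order of the indices. Thus $K\Omega\approx\Omega$, and $KT\approx K\Omega S^\top\approx\Omega S^\top\approx T$.
\end{proof}

Define a product on $\cV$ by $\by\star\bz=S^\top(\by\otimes\bz)$. For $u,v\in V(G)$, let $\by_{uv}=\bx_u\star\bx_v$.

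\begin{lemma}\label{lem:idempotent}
$\displaystyle\sum_{u,v}\norm{\by_{uv}\otimes\by_{uv}-U\by_{uv}}^2\lesssim\cE$.
\end{lemma}
\begin{proof}
Let $\cJ$ be the bilinear map on $\cV\otimes\cV$ with $\cJ(\by\otimes\by',\bz\otimes\bz')=(\by\star\bz)\otimes(\by'\star\bz')$. Put $\beta_v=\alpha_v-S\bx_v$. Then
\[
\by_{uv}\otimes\by_{uv}=\cJ(\alpha_u,\alpha_v)=\cJ(\alpha_u,\beta_v)+\cJ(\beta_u,S\bx_v)+\cJ(S\bx_u,S\bx_v).
\]
We show that the first two terms are negligible, that the third is close to $S\by_{uv}$, and that $S\by_{uv}$ is close to $U\by_{uv}$.

\smallskip
\emph{The first two terms.} Let $\mathcal K$ be the symmetric operator on $\cV^{\otimes4}$ that applies $K$ to factors $1,3$ and to factors $2,4$. By Lemma~\ref{lem:S}, $\normop{\mathcal K}\lesssim1$ and $\mathcal KT\approx T$. Since $\ip{\by\star\bz}{\by'\star\bz'}=\ip{\by\otimes\by'}{K(\bz\otimes\bz')}$, any two families $(\xi_u)$ and $(\zeta_v)$ in $\cV\otimes\cV$ satisfy
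\[
\sum_{u,v}\norm{\cJ(\xi_u,\zeta_v)}^2=\Bigl\langle\sum_u\xi_u\otimes\xi_u,\ \mathcal K\sum_v\zeta_v\otimes\zeta_v\Bigr\rangle .
\]
By Lemma~\ref{lem:S}(iii),
\[
N:=\sum_v\beta_v\otimes\beta_v=T-\Omega S^\top-S\Omega^\top+SFS^\top\approx0 .
\]
The squared norms of the first two terms sum to $\ip{\mathcal KT}N$ and $\ip N{\mathcal K(SFS^\top)}$, respectively. Each of these is $\ip TN+O(\cE)$.

To bound $\ip TN$, write $TS=\Omega+E_1$ and $SF=\Omega+E_2$, where $E_1\approx0$ and $E_2\approx0$. Then
\[
\ip TN=\norm T^2-2\ip{TS}\Omega+\ip{TS}{SF}=\norm T^2-\norm\Omega^2-\ip{E_1-E_2}\Omega+\ip{E_1}{E_2}.
\]
By~\eqref{eq:R},
\[
\ip{E_1-E_2}\Omega=\ip S{T\Omega-\Omega F}=\sum_v(\mu_v^2-\mu_v)\ip{\alpha_v}{S\bx_v}\lesssim\sum_v\mu_v^{7/2}\le\cE .
\]
With~\eqref{eq:norms}, this gives $\ip TN\lesssim\cE$.

\smallskip
\emph{The third term.} We have $\cJ(S\bx_u,S\bx_v)-S\by_{uv}=Y(\bx_u\otimes\bx_v)$, where $Y$ has entries
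\[
Y_{(j,k),(a,b)}=\sum_{c,d,c',d'}S_{acd}S_{bc'd'}S_{jcc'}S_{kdd'}-H_{abjk}=(K^2)_{(a,j),(k,b)}-H_{abjk}.
\]
By parts (iii) and (iv) of Lemma~\ref{lem:S},
\[
(R\otimes I)K^2\approx TK\approx T\qquad\text{and}\qquad K^2(I\otimes R)\approx KT\approx T .
\]
The tensors $(s_aH_{abjk})$ and $(s_bH_{abjk})$ are also $\approx T$. As $T$ is symmetric, we get $Y(R\otimes I)\approx0$ and $Y(I\otimes R)\approx0$. Using $F\preceq R$,
\[
\sum_{u,v}\norm{Y(\bx_u\otimes\bx_v)}^2=\tr\bigl(Y(F\otimes F)Y^\top\bigr)\le\tr\bigl(Y(R\otimes R)Y^\top\bigr)=\ip{Y(R\otimes I)}{Y(I\otimes R)}\lesssim\cE .
\]

\smallskip
\emph{Replacing $S$ by $U$.} Again using $F\preceq R$,
\[
\sum_{u,v}\norm{(S-U)\by_{uv}}^2\le\norm{(R^{1/2}\otimes R^{1/2})S(S-U)^\top}^2 .
\]
By Lemma~\ref{lem:S}(ii), the matrix on the right is $\approx UR(S-U)^\top\approx0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tensor}]
We first embed $\cV$ in a larger space. Let $\mathcal P=V(G)\times V(G)$, and let $(\bff_p)_{p\in\mathcal P}$ be the standard basis of $\R^{\mathcal P}$. Define $W:\cV\otimes\cV\to\R^{\mathcal P}$ by
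\[
(W\xi)_{uv}=\ip\xi{R^{-1/2}\bx_u\otimes R^{-1/2}\bx_v}.
\]
Then $W^\top W=Q\otimes Q$, where $Q=R^{-1/2}FR^{-1/2}\preceq I$. So $\widetilde W=W\oplus(I-Q\otimes Q)^{1/2}$ is an isometry from $\cV\otimes\cV$ into $\cV'=\R^{\mathcal P}\oplus(\cV\otimes\cV)$. Let $\iota=\widetilde WU$. Since $\Omega\be_i=s_iU\be_i$,
\[
(I\otimes I\otimes\iota)\Omega=\sum_iU\be_i\otimes\widetilde W\Omega\be_i .
\]
We have $I-Q\otimes Q\preceq(I-Q)\otimes I+I\otimes(I-Q)$. So replacing $\widetilde W$ by $W$ causes a squared error of at most $2\tr((I-Q)R^2)=2\tr(R^2-RF)\le2\cE$. By Lemma~\ref{lem:S}(ii), we may then replace $\Omega$ on the right by $(R^{1/2}\otimes R^{1/2})S$. The $p$th coordinate of $W(R^{1/2}\otimes R^{1/2})S\be_i$ is $\ip{\be_i}{\by_p}$. With Lemma~\ref{lem:idempotent}, we obtain
\begin{equation}\label{eq:separable}
(I\otimes I\otimes\iota)\Omega\approx\sum_pU\by_p\otimes\bff_p\approx\sum_p\by_p\otimes\by_p\otimes\bff_p .
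\end{equation}

Next we cluster the vectors $\by_p$. Let $\eta_p=\norm{\by_p\otimes\by_p-U\by_p}$, so that $\sum_p\eta_p^2\lesssim\cE$ and $\bigl|\norm{\by_p}^2-\norm{\by_p}\bigr|\le\eta_p$. Fix a small absolute constant $\eta_0>0$. If $\eta_p>\eta_0$ or $\norm{\by_p}<1/2$, then $\norm{\by_p}^2\lesssim\eta_p$, so we may drop all such $p$ from~\eqref{eq:separable}. For each remaining $p$, the unit vector $\bc_p=\by_p/\norm{\by_p}$ satisfies
\[
\norm{\bc_p-\by_p}\le2\eta_p\qquad\text{and}\qquad\norm{\bc_p\otimes\bc_p-U\bc_p}\lesssim\eta_p .
\]

Go through the remaining indices in order of increasing $\eta_p$. If an earlier center $p'$ satisfies $|\ip{\bc_p}{\bc_{p'}}|>1/2$, assign $p$ to one such center. Otherwise make $p$ a center and assign it to itself. In the first case, $z=\ip{\bc_p}{\bc_{p'}}=\ip{U\bc_p}{U\bc_{p'}}$ satisfies $z=z^2+O(\eta_0)$, so $z>1/2$. Since $U$ is an isometry and $\eta_{p'}\le\eta_p$,
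\[
\sqrt{1+z}\,\norm{\bc_p-\bc_{p'}}=\norm{\bc_p\otimes\bc_p-\bc_{p'}\otimes\bc_{p'}}\le\norm{\bc_p-\bc_{p'}}+O(\eta_p).
\]
Hence $\norm{\bc_p-\bc_{p'}}\lesssim\eta_p$, and we may replace each $\by_p$ in~\eqref{eq:separable} by the vector of its center.

Write $\bc_1,\dots,\bc_r$ for the vectors of the centers. Define $q_i>0$ and a unit vector $\bg_i$ by $q_i\bg_i=\sum_p\bff_p$, where the sum is over the $p$ assigned to the $i$th center. The $\bg_i$ are orthonormal. From now on, identify $\cV$ with its image $\iota(\cV)\subseteq\cV'$. We have shown that
\[
\Omega\approx\Omega':=\sum_iq_i\,\bc_i\otimes\bc_i\otimes\bg_i,\qquad\text{where }|\ip{\bc_i}{\bc_j}|\le\tfrac12\text{ for }i\ne j .
\]

Finally we use the symmetry of $\Omega$. It gives $\Omega'\approx\Omega'':=\sum_iq_i\,\bg_i\otimes\bc_i\otimes\bc_i$, and both tensors have squared norm $\sum_iq_i^2$. Let $b_{ij}=\ip{\bc_i}{\bg_j}$, so that $\sum_jb_{ij}^2\le1$. Using $2q_iq_j|b_{ij}b_{ji}|\le q_i^2b_{ij}^2+q_j^2b_{ji}^2$, we get
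\[
\ip{\Omega'}{\Omega''}=\sum_{i,j}q_iq_jb_{ij}b_{ji}\ip{\bc_i}{\bc_j}\le\sum_iq_i^2b_{ii}^2+\frac12\sum_iq_i^2(1-b_{ii}^2).
\]
Thus $\sum_iq_i^2(1-b_{ii}^2)\le\norm{\Omega'-\Omega''}^2\lesssim\cE$. Consequently,
\[
\Bigl\|\Omega'-\sum_iq_i\bg_i^{\otimes3}\Bigr\|^2=\sum_iq_i^2\norm{\bc_i\otimes\bc_i-\bg_i\otimes\bg_i}^2=2\sum_iq_i^2(1-b_{ii}^2)\lesssim\cE,
\]
and so $\Omega\approx\sum_iq_i\bg_i^{\otimes3}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} B. Bollob\'as, A. Scott, Discrepancy in graphs and hypergraphs, in: More Sets, Graphs and Numbers, Bolyai Soc. Math. Stud. 15, Springer, 2006, 33--56.

\bibitem{BDHR} A. Boralevi, J. Draisma, E. Horobe\c t, E. Robeva, Orthogonal and unitary tensor decomposition from an algebraic perspective, Israel J. Math. 222 (2017) 223--260.

\bibitem{Ca} D. de Caen, Large equiangular sets of lines in Euclidean space, Electron. J. Combin. 7 (2000) R55.

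\bibitem{CCKS} A.R. Calderbank, P.J. Cameron, W.M. Kantor, J.J. Seidel, $\Z_4$-Kerdock codes, orthogonal spreads, and extremal Euclidean line-sets, Proc. London Math. Soc. 75 (1997) 436--480.

\bibitem{EGK} P. Erd\H os, A. Gy\'arf\'as, Y. Kohayakawa, The size of the largest bipartite subgraphs, Discrete Math. 177 (1997) 267--271.

\bibitem{Ho} A.J. Hoffman, On spectrally bounded graphs, in: A Survey of Combinatorial Theory, North-Holland, 1973, 277--283.

\bibitem{JTY} O. Janzer, I. Tomon, F. Yip, Tight bounds for positive discrepancy via eigenvalues, arXiv:2609.37961.

\bibitem{JMTZ} Z. Jin, A. Milojevi\'c, I. Tomon, S. Zhang, From small eigenvalues to large cuts, and Chowla's cosine problem, arXiv:2509.03490.

\bibitem{KKY} H.K. Kim, J.H. Koolen, J.Y. Yang, A structure theory for graphs with fixed smallest eigenvalue, Linear Algebra Appl. 504 (2016) 1--13.

\bibitem{KGYY} J.H. Koolen, B. Gebremichel, J.Y. Yang, Q. Yang, Sesqui-regular graphs with fixed smallest eigenvalue, arXiv:1904.01274.

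\bibitem{LKH} T.-C. Lin, I.H. Kim, M.-H. Hsieh, A new operator extension of strong subadditivity of quantum entropy, Lett. Math. Phys. 113 (2023) 68.

\bibitem{LR} R. Longo, J.E. Roberts, A theory of dimension, $K$-Theory 11 (1997) 103--159.

\bibitem{RST} E. R\"aty, B. Sudakov, I. Tomon, Positive discrepancy, MaxCut, and eigenvalues of graphs, arXiv:2311.02070.

\bibitem{Sh} A. Shankar, A quarter-power bound for Chowla's cosine problem, arXiv:2611.11144.

\bibitem{XZ} L. Xu, B. Zhou, Positive discrepancy of graphs far from Tur\'an graphs, arXiv:2610.02681.

\bibitem{Yip} F. Yip, Lower bounds for the magnitude of the minimum eigenvalue of graphs with applications to MaxCut and Chowla's cosine problem, arXiv:2610.01657.

\end{thebibliography}
\end{document}
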